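\documentclass{article}

\usepackage{amsmath,amssymb,latexsym}

\title{The Schwarz list for Fuchsian systems\\ with few accessory parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill $\Box$\medskip}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
The lists of Schwarz and of Beukers and Heckman describe the hypergeometric
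equations whose solutions are algebraic. This article extends them to all rigid
Fuchsian systems of large rank, with any number of singular points and any local
multiplicities. More generally, there is an absolute constant $C$ such that an
irreducible Fuchsian system with finite monodromy and $a$ accessory parameters has
rank at most $C(a+1)$, with three kinds of exceptions: hypergeometric systems,
quadratic transforms of well-poised hypergeometric systems, and systems whose
projective monodromy factors through a plane crystallographic group. The linear
order of the bound is best possible. It follows that rigid systems with algebraic
solutions have a bounded number of non-scalar singularities, and Darboux curves of
bounded genus.
\end{abstract}

\section{Introduction}

It is an old problem to decide which classical special functions are algebraic.
The purpose of this article is to solve it, in all large ranks, for the
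differential equations that have no accessory parameters or few of them.

Consider a system
\begin{equation}
\frac{dY}{dz}=A(z)\,Y
\end{equation}
of rank $n$ on $\PP^1$, with regular singularities and irreducible monodromy. Its
solutions are algebraic if and only if the monodromy group is finite. Let $T_s$ be
the local monodromy at $s$, and let $Z(T_s)$ be its centralizer. The number of
{\em accessory parameters} is
\begin{equation}\label{eq:a}
a=2-2n^2+\sum_s\big(n^2-\dim Z(T_s)\big).
\end{equation}
It counts the deformations of the monodromy that keep the local conjugacy classes
fixed. The system is {\em rigid} if $a=0$. Like the Gauss hypergeometric equation,
a rigid system is determined by its local data. The ${}_nF_{n-1}$ equations and the
Pochhammer equations are rigid, and Katz \cite{Katz} constructed all other rigid
systems. Their {\em spectral types}, that is, the patterns of eigenvalue
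multiplicities of the $T_s$, quickly become numerous as $n$ grows.

The algebraic cases have been listed for particular spectral types.
\begin{itemize}
\item Schwarz \cite{Schwarz} treated the Gauss equation. Vid\=unas \cite{Vidunas}
expressed its tetrahedral, octahedral and icosahedral solutions as radical
functions on {\em Darboux curves} of genus 0 or 1.
\item Beukers and Heckman \cite{BH} treated ${}_nF_{n-1}$. The primitive cases form
one infinite family and a finite table.
\item Haraoka \cite{Haraoka} treated the Pochhammer equation. Radchenko and
Rodriguez Villegas \cite{RRV} studied Goursat's rigid systems of rank 4.
\end{itemize}
For arbitrary rigid systems, Katz \cite[Chapter 9]{Katz} proved Grothendieck's
$p$-curvature criterion for finite monodromy. Belkale \cite{Belkale} showed that in
rank $n>1$ the monodromy is never finite if the orders of all $T_s$ divide one
prime. We know of no earlier classification in which the spectral type is left free.

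We prove that in large rank there are only three sources of rigid systems with
finite monodromy: the Beukers--Heckman list, a quadratic transformation, and
elliptic curves. The list is the same if we allow up to $cn$ accessory parameters,
for a small constant $c>0$. The precise statement is Theorem \ref{main}. We do not
compute the constant, and we do not enumerate the exceptions of bounded rank.

The result is a linear analogue of the Guralnick--Thompson conjecture \cite{GT} on
coverings of bounded genus. The proof of that conjecture was completed by Frohardt
and Magaard \cite{FM}, and Neftin and Zieve \cite{NZ} refined it in large degree. We
borrow two ideas from this literature. The first is that small character ratios
force a Euclidean signature. The second is that a covering whose fiber square has
small genus is almost uniformly ramified. To handle arbitrary linear groups, we use
an exact formula for the accessory parameters of a direct image (Lemma
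\ref{variance}), and a commutator argument that needs character estimates only
inside a minimal normal subgroup. The proof uses the classification of finite
simple groups.

The list is presented in \S\ref{list}, with explicit solutions. Direct images are
studied in \S\ref{images}, and primitive monodromy groups in \S\ref{primitive}.
Section \ref{proofs} completes the proofs. The Appendix states the known results
that we use.

\section{The list}\label{list}

From now on, a {\em system} on a smooth projective curve $X$ means a local system
{\em with finite monodromy group} on the complement of a finite subset of $X$; see
Appendix \ref{app:systems}. A {\em twist} is a tensor product with a system of rank
1. Two systems on $\PP^1$ are {\em equivalent} if they differ by a twist and a
M\"obius transformation. An irreducible system is {\em primitive} if it is not a
direct image under a covering of degree greater than 1. For a system $V$ on $\PP^1$
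we put
\[
\rho(V)=\sum_{s\in\CC^*}\rank(T_s-1).
\]
We write $\mu_e$ for the group of $e$-th roots of unity, and use the coverings
\[
[m](x)=x^m,\qquad \varphi_{k,l}(x)=x^k(1-x)^l,\qquad \pi(x)=x+1/x.
\]

\begin{definition}\rm
Let $V$ be a system on $\PP^1$.
\begin{itemize}
\item $V$ is {\em hypergeometric} if it is irreducible and $\rho(V)=1$. Its singular
point in $\CC^*$ is denoted by $t$. It is {\em well-poised} if, in addition, $T_0$
and $T_\infty$ have the same eigenvalues.
\item $V$ is {\em trinomial} if it is equivalent to the system $P_{k,l}$ defined by
$(\varphi_{k,l})_*\one=\one\oplus P_{k,l}$, for coprime positive integers $k,l$. Here
$\one$ is the trivial system of rank 1.
\item $V$ is {\em Euclidean} if there are positive integers $d_s$ $(s\in\PP^1)$ such
that $\sum_s(1-1/d_s)=2$ and every $T_s^{d_s}$ is scalar.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $V$ be an
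irreducible system on $\PP^1$ with finite monodromy, of rank $n$ and with $a$
accessory parameters. If $n>C(a+1)$, then $V$ is equivalent to one of the following:
\begin{itemize}
\item[\rm (H)] a hypergeometric system;
\item[\rm (Q1)] a system whose pull-back by $\pi$ is a well-poised hypergeometric
system;
\item[\rm (Q2)] $\pi_*H$, where $H$ is a well-poised hypergeometric system with
$t\neq\pm1$;
\item[\rm (E)] a Euclidean system.
\end{itemize}
If moreover $V$ is primitive, then it is trinomial or Euclidean.

Conversely, the systems {\rm (H)}, {\rm (Q1)}, {\rm (Q2)} are rigid, and irreducible
Euclidean systems have $a=0$ or $a=2$.
\end{theorem}

Following \cite{Vidunas}, we call $D\to\PP^1$ a {\em Darboux covering} for $V$ if the
pull-back of $V$ has a subsystem of rank 1, that is, a radical solution. We omit the
minimality condition of \cite{Vidunas}; imposing it can only lower the degree and
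the genus.

\begin{corollary}\label{cor}
Fix $a_0\ge0$, and consider all irreducible systems on $\PP^1$ with finite monodromy
and $a\le a_0$, in all ranks $n$.
\begin{enumerate}
\item[(i)] The number of points with non-scalar local monodromy is bounded.
\item[(ii)] The primitive systems that are neither trinomial nor Euclidean give only
finitely many tuples of non-trivial projective local monodromies, up to conjugation.
\item[(iii)] Apart from cyclic and alternating groups, only finitely many simple
groups are composition factors of the monodromy groups.
\item[(iv)] There is a constant $C'$ such that each system has a Darboux covering of
degree at most $C'n$, by a curve of genus at most $C'$.
\end{enumerate}
\end{corollary}

In the rest of this section we describe the families and prove the converse part of
the theorem.

\subsection{Hypergeometric systems}\label{list:h}

These are the systems of ${}_nF_{n-1}(z/t)$. Both $T_0$ and $T_\infty$ have simple
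eigenvalues (Appendix \ref{app:levelt}), so $a=0$ by (\ref{eq:a}). Write a
hypergeometric system as $f_*W$ with $W$ primitive. Formula (\ref{eq:rho}) below and
the Hurwitz formula leave two possibilities, up to a change $z\mapsto cz^{\pm1}$.
\begin{itemize}
\item $f=[m]$, and $W$ is hypergeometric. By \cite[Theorem 7.1]{BH}, $W$ is trinomial
or has rank at most 8. The solutions of $P_{k,l}$ are spanned by the differences of
the roots of $\varphi_{k,l}(x)=z$.
\item $f=\varphi_{k,l}$, and $W$ has rank 1. The solutions are spanned by the
branches of $x^\alpha(1-x)^{\alpha'}$, with $\alpha,\alpha'\in\QQ$.
\end{itemize}

\subsection{Quadratic transforms}

Let $H$ be well-poised, and put $\iota(x)=1/x$. If $t=\pm1$, then $\iota^*H\cong H$ by
Levelt's theorem. Hence $H=\pi^*V$ for some system $V$, and $a(V)\le a(H)=0$. These
are the systems (Q1). They belong to the even and odd families of Simpson
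\cite{Simpson}. If $t\ne\pm1$, then $\iota^*H\not\cong H$, so $\pi_*H$ is irreducible.
Its singular points are $2,-2,\infty,t+1/t$, and (\ref{eq:a}) gives
\[
a=2-2n^2+\tfrac12n^2+\tfrac12n^2+(n^2-2n)+(2n-2)=0.
\]
If $H$ is well-poised, so is $[m]_*H$. For example, let $\alpha\in\QQ$ with
$2\alpha\notin\ZZ$, and let $t_0\in\CC^*$ with $t_0^{2m}\ne1$. As functions of
$z=x^m+x^{-m}$, the branches of
\begin{equation}
\left(\frac{(x-1)^2}{x}\right)^{\alpha}\qquad\mbox{and}\qquad
\left(\frac{(x-t_0)^2}{x}\right)^{\alpha}
\end{equation}
span systems of types (Q1) and (Q2), of ranks $m$ and $2m$ respectively. One can also
start from any Gauss equation in Schwarz's list with two equal exponent differences.

\subsection{Euclidean systems}\label{list:e}

The integers $d_s>1$ form one of the signatures $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$,
$(2,3,6)$. Put $d=\max d_s$. There is a cyclic covering $\varpi:E\to E/\mu_d=\PP^1$ by
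an elliptic curve, with branching indices $d_s$. The projective monodromy of
$\varpi^*V$ is unramified, hence abelian. In particular, the monodromy group of $V$
is solvable.

Let $V$ be irreducible. Then $\varpi^*V$ is a sum of $k$ non-isomorphic irreducible
systems, permuted cyclically by $\mu_d$, where $k$ divides $d$. The system
$\End\varpi^*V$ is a sum of unramified characters, exactly $k$ of which are trivial.
So its first cohomology is $H^1(E,\CC)\otimes\CC^k$. The group $\mu_d$ acts on
$H^1(E,\CC)$ by two faithful characters. Taking invariants, we get $a=2$ if $k=d$,
and $a=0$ otherwise.

Each summand of $\varpi^*V$ has a nilpotent monodromy group. It is therefore the
direct image of a system of rank 1 under an isogeny. Hence $V$ has a Darboux curve of
genus 1, of degree at most $6n$.

Rigid Euclidean systems exist in every rank $n$. Let $\mathcal O$ be the origin of
$E$, and let $\psi_n$ be the division function, with divisor $E[n]-n^2\mathcal O$.
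Consider the radical functions
\begin{equation}
h(P)\,\psi_n(P)^{-1/n},\qquad h\in H^0(E,n\mathcal O),
\end{equation}
as functions of $z=\varpi(nP)$. Comparison of divisors shows that this space is
preserved by the Galois group $E[n]\rtimes\mu_d$. The subgroup $E[n]$ acts by the
classical irreducible projective representation on theta functions of order $n$. So
$k=1$. For the role of these four signatures in the Deligne--Simpson problem, see
\cite{EOR}.

\subsection{Sharpness}

Let $L$ have rank 1 and exactly two singular points $t_1,t_2$ in $\CC^*$, with
$t_1^n\ne t_2^n$. Then $[n]_*L$ is irreducible, and $a=2n-2$. For $n\ge3$ it is not in
the list. So the bound $C(a+1)$ cannot be replaced by a sublinear one.

\section{Direct images}\label{images}

Let $V$ be a system of rank $n$ on a curve $X$ of genus $g(X)$. For $x\in X$, let
$u^V_x(\lambda)$ be the multiplicity of $\lambda$ as an eigenvalue of $T_x$. We use the
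$\ell^2$ norm for functions on $\CC^*$, so that $\|u^V_x\|^2=\dim Z(T_x)$. Put
\begin{equation}\label{eq:b}
b(V)=(2g(X)-2)\,n^2+\sum_{x\in X}\big(n^2-\|u_x^V\|^2\big).
\end{equation}
This integer depends only on the projective monodromy. A non-scalar $T_x$ contributes
at least $2n-2$ to the sum. If $V$ is irreducible, then $b(V)=a(V)-2\ge-2$.

\begin{definition}\rm
A sequence of systems $V$, possibly reducible, is {\em almost rigid} if the ranks $n$
tend to infinity and $\limsup b(V)/n\le0$.
\end{definition}

If Theorem \ref{main} were false, its counterexamples for $C=1,2,\ldots$ would form an
almost rigid sequence. So it is enough to find a member of the required kind in each
almost rigid sequence of irreducible systems. We omit the index of a sequence, and the
symbols $O$ and $o$ refer to it. {\em All conclusions about sequences are understood
after passing to a subsequence.} In particular, a positive integer quantity is either
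constant or tends to infinity.

\begin{lemma}\label{genus}
An almost rigid sequence with non-abelian projective monodromy groups consists of
systems on $\PP^1$.
\end{lemma}
\proof If $g(X)\ge2$, then $b(V)\ge2n^2$. If $g(X)=1$, then some $T_x$ is non-scalar, so
$b(V)\ge2n-2$. \qed

\subsection{Accessory parameters of a direct image}

Let $f:X\to\PP^1$ be a covering of degree $m$, with branching indices $e_x$. Let $N_s$
be the number of points in $f^{-1}(s)$. Let $W$ be a system of rank $w$ on $X$, and put
$V=f_*W$, $n=mw$. For $x\in X$, the symbols $T_x$ and $u_x$ refer to $W$. Define
\[
v_x(\lambda)=\frac{u_x(\lambda^{e_x})}{e_x},\qquad
\delta(x,y)=e_xe_y\,\|v_x-v_y\|^2.
\]
Then $e_x\|v_x\|^2=\|u_x\|^2$ and $u^V_s=\sum_{f(x)=s}e_xv_x$. In particular,
\begin{equation}\label{eq:rho}
\rho(V)=\sum_{f(x)\in\CC^*}\big(e_xw-u_x(1)\big).
\end{equation}

\begin{lemma}\label{variance}
We have
\[
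b(V)-m\,b(W)=\sum_{\{x,y\}}\delta(x,y)
=m\sum_{x\in X}e_x\Big\|v_x-\frac1m\,u^V_{f(x)}\Big\|^2,
\]
where $\{x,y\}$ runs over the unordered pairs with $f(x)=f(y)$. In particular,
$b(W)/w\le b(V)/n$.
\end{lemma}
\proof The Hurwitz formula $2g(X)-2=-2m+\sum_x(e_x-1)$ gives
\[
m\,b(W)=-2n^2+\sum_s\Big(n^2-m\sum_{f(x)=s}\|u_x\|^2\Big).
\]
So the fiber over $s$ contributes $m\sum e_x\|v_x\|^2-\|\sum e_xv_x\|^2$ to
$b(V)-m\,b(W)$. Since $\sum e_x=m$ on the fiber, the claim follows from the two usual
expressions for a variance. \qed

\begin{lemma}\label{count}
Divide a fiber of $f$ into classes according to the function $v_x$. If $k$ points lie
outside a largest class, then the fiber contributes at least $mk/(3w^2)$ to
$\sum\delta(x,y)$.
\end{lemma}
\proof Put $e=\gcd(e_x,e_y)$. We have
\[
\delta(x,y)=e_y\|u_x\|^2+e_x\|u_y\|^2-2\langle e_xv_x,e_yv_y\rangle.
\]
The function $e_xv_x$ is a sum of $w$ indicator functions of cosets of $\mu_{e_x}$. A
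coset of $\mu_{e_x}$ and a coset of $\mu_{e_y}$ share $0$ or $e$ points. Hence
$\delta(x,y)$ is a multiple of $e$, and $\delta(x,y)\ge e_x+e_y-2w^2e$. If
$v_x\ne v_y$, it follows that $e_x+e_y\le3w^2\,\delta(x,y)$. Now sum over the pairs in
different classes. Each point occurs in at least $k$ of them. \qed

\subsection{Direct images of systems of bounded rank}

In this subsection, $V=f_*W$ is an almost rigid sequence and $W$ is irreducible of
constant rank $w$. So $m\to\infty$. We do not assume that $V$ is irreducible until
Lemma \ref{bounded}.

\begin{lemma}\label{shape}
After a twist and a M\"obius transformation, one of the following holds:
\begin{enumerate}
\item[(a)] $V$ is Euclidean;
\item[(b)] $\rho(V)=O(1)$;
\item[(c)] $\pi^*V$ is almost rigid, and $\rho(\pi^*V)=O(1)$.
\end{enumerate}
No twist is needed if $W=\one$.
\end{lemma}
\proof Lemma \ref{variance} gives $-2\le b(W)\le0$ and $\sum\delta(x,y)=O(m)$. So
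$g(X)\le1$, and $W$ has $O(1)$ non-scalar local monodromies. Choose a largest class in
each fiber. Call $x$ {\em ordinary} if it lies in that class and $T_x$ is scalar. By
Lemma \ref{count}, all but $O(1)$ points of $X$ are ordinary. The ordinary points over
$s$ have a common index $e_s$ and a common scalar monodromy $\lambda_s$.

A branched fiber consisting of ordinary points contributes at least $m/2$ to the total
branching, which is at most $2m$. So only $O(1)$ fibers are branched or contain a
non-ordinary point. We call them {\em special}, and we may assume that their number is
constant.

Consider a special fiber with $N_s\to\infty$. Clearly $e_s=O(m/N_s)$. A point $x$ in the
class of the ordinary points has $e_x\le e_s$, by comparison of the supports of the
functions $v$. For any other point $x$ of the fiber, the proof of Lemma \ref{count}
gives $(N_s-O(1))\,e_x=O(m)$. Hence $e_x=O(m/N_s)$ throughout the fiber. It follows that
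$m=N_se_s+O(m/N_s)$, so
\[
N_s=m/e_s+O(1).
\]
Put $d_s=e_s$ if $N_s\to\infty$ and $e_s$ is constant. Otherwise put $d_s=\infty$; then
$N_s=o(m)$. For the non-special fibers put $d_s=1$. Dividing the Hurwitz formula by $m$,
we get $\sum(1-1/d_s)=2$. For finite $d_s$, let
$K_s=\{\lambda:\lambda^{d_s}=\lambda_s\}$. Then
\begin{equation}\label{eq:flat}
u^V_s=\frac n{d_s}\,1_{K_s}+O(1),
\end{equation}
where the error is bounded in the $\ell^1$ norm and vanishes for the non-special fibers.

Suppose that all $d_s$ are finite. Let $\nu_s$ be the sum of $u^V_s$ outside $K_s$. Then
$\|u_s^V\|^2=(n-\nu_s)^2/d_s+O(1)$, so $b(V)=2n\sum\nu_s/d_s+O(1)$. Therefore all $\nu_s$
vanish, and (a) holds.

Otherwise the signature is $(\infty,\infty)$ or $(2,2,\infty)$. Place its points at
$0,\infty$ or at $2,-2,\infty$ respectively. Twist so that $\lambda_s=1$ whenever $d_s$
is finite. In the first case (\ref{eq:flat}) gives (b). In the second case it gives
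$\rho(\pi^*V)=O(1)$, and
\[
b(\pi^*V)-2b(V)=\frac12\sum_{s=\pm2}\ \sum_\lambda
\big(u_s^V(\lambda)-u_s^V(-\lambda)\big)^2=O(1).
\]
So (c) holds. \qed

\begin{lemma}\label{budget}
If $\rho(V)=O(1)$, then $X=\PP^1$ and one of the following holds:
\begin{enumerate}
\item[(i)] $f=[m]$ in a suitable coordinate, and $\rho(V)\le1$;
\item[(ii)] $w=1$, $\rho(V)=1$ and $N_0+N_\infty=3$;
\item[(iii)] $w=1$, $\rho(V)=2$, $N_0+N_\infty=4$ and $b(V)\le-4$. Moreover, $e_x$ and
$T_x$ are constant on $f^{-1}(0)$ and on $f^{-1}(\infty)$.
\end{enumerate}
\end{lemma}
\proof Call a point $x$ over $\CC^*$ {\em bad} if $e_x>1$ or $T_x\ne1$. By
(\ref{eq:rho}), there are $O(1)$ bad points, and their indices are bounded. The fiber of
a bad point $x$ contains $m-O(1)$ points $y$ that are not bad. For each of them,
$\delta(x,y)$ is equal to
\[
\varepsilon_x=(e_x-1)\,w^2+\|u_x-w\,1_{\{1\}}\|^2.
\]
Lemma \ref{variance} now gives $\sum\varepsilon_x\le-b(W)\le2$. If $T_x\ne1$, the last
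term of $\varepsilon_x$ is at least 2, with equality only if $\rank(T_x-1)=1$.

If $f$ is unbranched over $\CC^*$, we obtain (i). Otherwise $w=1$, $b(W)=-2$, $X=\PP^1$,
and $T_x=1$ over $\CC^*$. The total branching over $\CC^*$ is then $\rho(V)\in\{1,2\}$,
and $N_0+N_\infty=\rho(V)+2$ by the Hurwitz formula. If $\rho(V)=2$, the fibers over
$\CC^*$ contribute $2(m-2)$, $2(m-3)$ or $2(m-4)$ to $\sum\delta(x,y)$. So the fibers
over $0$ and $\infty$ contribute $o(m)$. By Lemma \ref{count} they contribute 0, and
(iii) follows. \qed

\begin{lemma}\label{bounded}
If $V$ is irreducible and $W$ is primitive, then $V$ is equivalent to a system of type
{\rm (H)}, {\rm (Q1)}, {\rm (Q2)} or {\rm (E)}.
\end{lemma}
\proof An irreducible system of rank greater than 1 has $\rho\ge1$ and $b\ge-2$. So
whenever Lemma \ref{budget} applies to an irreducible system, case (i) or (ii) holds and
the system is hypergeometric. This settles case (b) of Lemma \ref{shape}. Consider case
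(c). Note that if $V=\pi_*H$ with $H$ well-poised, then $t\ne\pm1$, because $V$ is
irreducible.

Suppose that $f=\pi\circ f'$, and put $H=f'_*W$, $m'=m/2$. Then $H$ is irreducible and
almost rigid, and $\rho(H)\le\rho(\pi^*V)$. So $H$ is hypergeometric. Lemma
\ref{variance}, applied to $\pi$, shows that $\Delta=\|u^H_0-u^H_\infty\|^2$ is $o(m)$. In
case (i), $\Delta$ is a multiple of $m'$. In case (ii), the indices of $f'$ over $0$ and
$\infty$ are $(k,l)$ and $(m')$ in some order. Then $\Delta$ is a multiple of
$e=\gcd(k,l)$, and $\Delta\ge2m'-4e$. Hence $\Delta=0$ or $\Delta\ge2m'/5$. In both cases
$\Delta=0$, and $V$ is of type (Q2).

Suppose that $f$ does not factor through $\pi$. Then the fiber product of $f$ and $\pi$ is
irreducible, and $\pi^*V=\widetilde f_*\widetilde W$. The pull-back $\widetilde W$ of $W$
is irreducible, since $W$ is primitive. So Lemma \ref{budget} applies to $\pi^*V$. The
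local data at $0$ and $\infty$ are identical. If $\pi^*V$ is irreducible, we get type
(Q1). Otherwise $V=\pi_*H$ and $\pi^*V=H\oplus\iota^*H$, with $H$ irreducible. Then
$\rho(\pi^*V)=2\rho(H)\ge2$. So case (iii) holds, with $N_0=N_\infty=2$, and $H$ is
hypergeometric. The function $u_0^H+u_\infty^H$ takes only the values 0 and 2, while each
summand takes only the values 0 and 1. Thus $H$ is well-poised, and we get type (Q2).
\qed

The next lemma is close to the results of \cite{NZ}. We deduce it from the lemmas above.

\begin{lemma}\label{perm}
Let $f:X\to\PP^1$ be a sequence of coverings of degree $m$, with monodromy group $A_m$ or
$S_m$. If $f_*\one$ is almost rigid, then $f=\varphi_{k,l}$ up to M\"obius
transformations, with $k,l$ coprime.
\end{lemma}
\proof Apply Lemma \ref{shape}. Case (a) is impossible, as the monodromy is not solvable.
In case (b) apply Lemma \ref{budget}. In its cases (i) and (iii), $f$ is a power of a
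rational function of degree at most 3, which the monodromy group forbids. So (ii) holds,
and $f=\varphi_{k,l}$. The integers $k,l$ are coprime because $f$ is indecomposable. In
case (c), the pull-back of $f$ by $\pi$ still has monodromy $A_m$ or $S_m$. By what we
just proved, it has $N_0+N_\infty=3$. But $N_0=N_\infty$ for a pull-back by $\pi$. \qed

\section{Primitive systems}\label{primitive}

Let $V$ be a system of rank $n$, with monodromy group $G$ and projective monodromy group
$\overline G$. For $g\in G$ put
\[
\Phi(g)=|\tr g|^2/n^2,\qquad c(g)=\dim Z(g)/n^2.
\]
The function $\Phi$ is the normalized character of $\End V$. Let $\EE_s$ denote the
average over the powers of $T_s$, so that $c(T_s)=\EE_s\Phi$. Then
\begin{equation}\label{eq:beta}
\beta(V):=\frac{b(V)}{n^2}=2g(X)-2+\sum_s\EE_s(1-\Phi).
\end{equation}
If $g$ is not scalar, then $1-c(g)\ge1/n$.

Nilpotent groups are monomial. So by Lemma \ref{genus}, an almost rigid sequence of
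primitive systems lives on $\PP^1$. We call a primitive system {\em basic} if
$\overline G$ has a minimal normal subgroup $\overline N$ whose preimage $N\subset G$ is
irreducible. Either $\overline N$ is abelian, or $\overline N=S^\ell$ for a non-abelian
simple group $S$. In the second case
\begin{equation}\label{eq:tensor}
V=U_1\otimes\cdots\otimes U_\ell
\end{equation}
as a representation of $N$. Each $U_j$ is a non-trivial irreducible projective
representation of $S$, and $G$ permutes the factors transitively.

\subsection{Basic systems without large alternating groups}

\begin{lemma}\label{lie}
Let $V$ be an almost rigid sequence of basic systems. Suppose that $\overline N$ is
abelian, or that $S$ is constant, or that $S$ is of Lie type. Then $V$ is Euclidean.
\end{lemma}
\proof {\em Step 1: traces on $\overline N$.} We have $|\overline N|\ge n^2\to\infty$. For
$h\in\overline N$ put $\theta(h)=|\tr h|/n$. We claim the following.
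\begin{itemize}
\item There is a constant $\gamma<1$ with $\theta(h)\le\gamma$ for all $h\ne1$.
\item For fixed $\varepsilon>0$, the set
$B_\varepsilon=\{h\in\overline N:\theta(h)\ge\varepsilon\}$ has $|\overline N|^{o(1)}$
elements.
\end{itemize}
If $\overline N$ is abelian, a non-scalar element of $N$ is conjugate to a different
scalar multiple of itself. So $\theta(h)=0$ for $h\ne1$.

Let $\overline N=S^\ell$. Then $\theta$ is the product of the corresponding ratios for the
$U_j$. The first claim is clear if $S$ is constant, and follows from Gluck's theorem
otherwise (Appendix \ref{app:char}). Hence the elements of $B_\varepsilon$ have $O(1)$
non-trivial coordinates, and $|B_\varepsilon|\le(\ell|S|)^{O(1)}$. This proves the second
claim if $\ell\to\infty$. If $\ell$ is constant, then $|S|\to\infty$. Let $\FF_q$ be the
field of definition of $S$. If $q\to\infty$, then $B_\varepsilon=\{1\}$ by Gluck's theorem.
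If $q$ is constant, then $S$ is a classical group of dimension $D\to\infty$. By the theorem
of Larsen, Shalev and Tiep, each coordinate of an element of $B_\varepsilon$ is a scalar
plus a matrix of bounded rank. So $|B_\varepsilon|\le q^{O(D)}$, whereas $\log|S|$ has order
$D^2$.

{\em Step 2: traces on $G$.} For $g\in G$, let $i(g)$ be the index in $\overline N$ of the
centralizer of the image of $g$. By Schur's lemma, $\Phi(g)$ is the average of
$\tr(g^{-1}hgh^{-1})/n$ over $h\in N$. The commutator takes $i(g)$ values in $\overline N$,
equally often. Therefore
\begin{equation}\label{eq:index}
\Phi(g)\le\varepsilon+|B_\varepsilon|/i(g).
\end{equation}
Also $\Phi(g)\le(1+\gamma)/2$ if $i(g)>1$. If $i(g)=1$ and $g$ is not scalar, then $g$ is
conjugate to a different scalar multiple of itself, so $\Phi(g)=0$. Thus
\begin{equation}\label{eq:gap}
\Phi(g)\le(1+\gamma)/2\qquad\mbox{for all non-scalar }g\in G.
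\end{equation}

{\em Step 3: the signature.} For every $d\ge1$ we have
\begin{equation}\label{eq:fejer}
d\,c(g)+\frac{1-\Phi(g^d)}{2d}\le1+2\sum_{0<j<d}\Phi(g^j).
\end{equation}
To see this, average the Fej\'er kernel $|1+\zeta+\cdots+\zeta^{d-1}|^2/d$ over the
eigenvalues $\zeta$ of $g$ on $\End V$. The average of $\zeta^j$ is $\Phi(g^j)$. The kernel
is equal to $d$ at $\zeta=1$, and is at least $|1-\zeta^d|^2/(4d)$ elsewhere.

By (\ref{eq:gap}) and (\ref{eq:fejer}) with $d=1$, each non-scalar $T_s$ contributes at
least $(1-\gamma)/4$ to (\ref{eq:beta}). So we may assume that their number $r$ is constant.
Label them so that $T_1\cdots T_r=1$ in $\overline G$. We may assume that each $\Phi(T_s^j)$
has a limit. Let $d_s$ be the least $j\ge1$ for which this limit is positive, or $\infty$ if
there is none. By (\ref{eq:fejer}),
\[
\limsup c(T_s)\le1/d_s.
\]
By (\ref{eq:gap}), the inequality is strict if $d_s$ is finite and $T_s^{d_s}$ is not
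scalar. Since $\beta(V)\to0$, we get $\sum(1-1/d_s)\le2$.

Suppose that this sum is less than 2. Consider the free group with generators
$\gamma_1,\ldots,\gamma_r$ and the relation $\gamma_1\cdots\gamma_r=1$. The normal subgroup
generated by the $\gamma_s^{d_s}$, for finite $d_s$, has finite index. So it is generated by
finitely many conjugates of these elements. Its image $K$ in $\overline G$ is a normal
subgroup of bounded index, generated by $O(1)$ elements $g$ with $\Phi(g)$ bounded away from
0. By (\ref{eq:index}), each of them has $i(g)=|\overline N|^{o(1)}$. Hence the centralizer
of $K$ in $\overline N$ is non-trivial. It is normal in $\overline G$, so it is equal to
$\overline N$. Each generator then has $i(g)=1$ and $\Phi(g)>0$, and is scalar by Step 2. So
$K=1$, which contradicts $|\overline G|\to\inf%
ty$.

Therefore the sum is equal to 2, and $T_s^{d_s}$ is scalar whenever $d_s$ is finite. For the
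signatures $(\infty,\infty)$ and $(2,2,\infty)$, the group $\overline G$ would have a cyclic
subgroup of index at most 2, forcing $n\le2$. So all $d_s$ are finite. \qed

\subsection{Alternating groups}

\begin{lemma}\label{alt}
Let $V$ be an almost rigid sequence of systems with $\overline G=A_M$ or $S_M$, such that
the preimage of $A_M$ is irreducible. Then $V$ is trinomial.
\end{lemma}
\proof We have $M\to\infty$ and $n\ge M-1$. The curve is $\PP^1$ by Lemma \ref{genus}. Let
$f$ be the covering of degree $M$ given by the natural action of $\overline G$, and write
$f_*\one=\one\oplus P$.

Suppose that $V$ is a twist of $P$. Since $P$ is a summand of $\End P$, we have
$h^1(P)\le a(V)$. Hence $b(f_*\one)=b(V)+2h^1(P)-2=o(M)$, and Lemma \ref{perm} gives the
result.

Suppose that $V$ is not a twist of $P$. Let $\alpha=\alpha(g)$ be the proportion of points
fixed by the permutation $g$. We claim that, uniformly in $g$,
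\begin{equation}\label{eq:cube}
1-\Phi(g)\ge\big(1-O(M^{-2})\big)(1-\alpha^3).
\end{equation}
We use the facts of Appendix \ref{app:char}, and distinguish two cases.

First let $n\le M^{O(1)}$. Then $V$ is a twist of the representation with partition
$(M-k,\mu)$, for constant $k\ge2$ and $\mu$. In its character polynomial we substitute
$X_1=\alpha M$, while $X_i\le(1-\alpha)M$ for $i\ge2$. All monomials other than $X_1^k$ have
total degree less than $k$. So the normalized character is $\alpha^k+O((1-\alpha)/M)$. For a
constant $A$ we obtain
\[
\Phi(g)\le\Big(\alpha^2+\frac{A(1-\alpha)}M\Big)^2
\le\alpha^4+(1-\alpha)\Big(\alpha^4+\frac{2A^2}{M^2}\Big)
\le\alpha^3+\frac{2A^2(1-\alpha)}{M^2}.
\]
This implies (\ref{eq:cube}).

Now let $\log n/\log M\to\infty$. Let $\Psi$ be the normalized character of the
representation of $S_M$ induced from the representation $\End V$ of $\overline G$. An
irreducible character $\chi$ occurs in it at most $\chi(1)$ times, because $V$ occurs at most
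$\chi(1)$ times in $V\otimes\chi$. Let $\kappa$ be the constant in (\ref{eq:msp}). There are
$O(1)$ characters of degree less than $M^{3/\kappa}$. So they account for a proportion
$\eta\le M^{-3}$ of the dimension. Applying (\ref{eq:msp}) to the others, we get
\[
\Psi(g)\le\eta+(1-\eta)\max(\alpha,1/M)^3.
\]
If $g$ has at least two fixed points, it commutes with a transposition, and
$\Phi(g)=\Psi(g)$. Otherwise $\Phi(g)\le2\Psi(g)=O(M^{-3})$. Again (\ref{eq:cube}) follows.

Put $\beta_j=-2+\sum_s\EE_s(1-\alpha^j)$. Then $\beta_2=\beta(f_*\one)\ge-4/M^2$ by
(\ref{eq:euler}). By (\ref{eq:beta}) and (\ref{eq:cube}), we have
$\beta_2\le\beta_3\le o(1/M)$. So $f_*\one$ is almost rigid. By Lemma \ref{perm}, one of the
$T_s$ is a transposition. This gives
\[
\beta_3-\beta_2=\sum_s\EE_s\big(\alpha^2(1-\alpha)\big)
\ge\frac1M\Big(1-\frac2M\Big)^2,
\]
a contradiction. \qed

\begin{lemma}\label{wreath}
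There is no almost rigid sequence of basic systems with $\overline N=A_M^\ell$,
$M\to\infty$ and $\ell\ge2$.
\end{lemma}
\proof Let $r=\dim U_j$ in (\ref{eq:tensor}), so that $r\to\infty$ and $n=r^\ell$. The action
on the factors defines a covering $f:Y\to\PP^1$ of degree $\ell$. The projective action of the
stabilizer on $U_1$ lifts to a system $U$ on $Y$. Its projective monodromy group is $A_M$ or
$S_M$, and $A_M$ acts irreducibly.

Let $g\in G$. If $g$ fixes the index $j$, let $\tau_j$ be the value of $\Phi$ for its
projective action on $U_j$. Otherwise put $\tau_j=0$. Let $\tau=\tau(g)$ be the mean of
$\tau_1,\ldots,\tau_\ell$. The trace of $g$ is a product over its cycles on the factors. A
cycle of length $e\ge2$ contributes a factor at most $r^{2-2e}\le r^{-e}$ to $\Phi(g)$. Hence
\[
\Phi(g)\le\prod_j\Big(\tau_j+\frac{1-\tau_j}r\Big)
\le\Big(\tau+\frac{1-\tau}r\Big)^\ell
\le\Big(\tau+\frac{1-\tau}{\sqrt n}\Big)^2.
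\]
The last step uses the convexity of $x^{\ell/2}$. The right-hand side is equal to
$\tau+(1-\tau)/n-\tau(1-\tau)(1-n^{-1/2})^2$. So
\[
1-\Phi(g)\ge(1-1/n)(1-\tau)+\tfrac14\,\tau(1-\tau).
\]
We have $\EE_s\tau=\frac1\ell\sum_{f(y)=s}c(T_y)$, where $T_y$ refers to $U$. The Hurwitz
formula turns this into $\sum_s\EE_s(1-\tau)=2+\beta(U)/\ell$. Put
$\Sigma=\sum_s\EE_s(\tau(1-\tau))$. Since $\beta(V)\le o(1/n)$, we conclude that
\begin{equation}\label{eq:wreath}
\Big(1-\frac1n\Big)\frac{\beta(U)}\ell+\frac\Sigma4\le\frac3n.
\end{equation}
In particular $b(U)\le4\ell r^{2-\ell}=O(1)$. By Lemma \ref{alt}, $U$ is trinomial. Then
$\beta(U)=-2/r^2$, and (\ref{eq:wreath}) gives $\Sigma=O(1/(\ell r^2))$.

Let $y\in Y$ be the point where $T_y$ is projectively a reflection. Put $s=f(y)$ and $e=e_y$.
If $j\equiv e\pmod{2e}$, then $e$ of the numbers $\tau_i$ for $T_s^j$ are equal to
$(1-2/r)^2$. For these powers $\tau\ge e/(2\ell)$ and $1-\tau\ge2e/(\ell r)$. One of $\tau$
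and $1-\tau$ is at least $1/2$, so $\tau(1-\tau)\ge e/(\ell r)$. These exponents $j$ have
density $1/(2e)$. Hence $\Sigma\ge1/(2\ell r)$, a contradiction. \qed

\subsection{Tensor products}

\begin{lemma}\label{prim}
An almost rigid sequence of primitive systems $V$ consists of trinomial or Euclidean systems
on $\PP^1$.
\end{lemma}
\proof For basic systems this follows from Lemmas \ref{lie}, \ref{alt} and \ref{wreath}, since
a non-abelian simple group of large order is alternating or of Lie type.

In general, let $\overline N$ be a minimal normal subgroup of $\overline G$. By primitivity,
the restriction of $V$ to $N$ is isotypic. Clifford theory gives a decomposition
$V=V'\otimes V''$ into projective representations, with $N$ irreducible on $V'$ and scalar on
$V''$. Both factors are primitive, because a system of blocks in a factor gives one in $V$. The
factor $V'$ is basic. By induction, $V$ is a twist of a product $V_1\otimes\cdots\otimes V_k$
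of basic systems, of ranks $n_1\ge\cdots\ge n_k\ge2$. We have $\Phi=\Phi_1\cdots\Phi_k$ with
$0\le\Phi_j\le1$. So every partial product has $\beta\le\beta(V)$, and it is almost rigid if
its rank tends to infinity.

Suppose that $n_1$ is bounded. By Jordan's theorem, the projective monodromy groups of the
$V_j$ have bounded order. Each non-scalar $T_s$ contributes at least $1/n_1$ to
(\ref{eq:beta}), so $\overline G$ has a bounded number of generators. Such a group has boundedly
many homomorphisms to groups of bounded order. Hence $|\overline G|$ is bounded, which is
impossible.

So $n_1\to\infty$, and $V_1$ is trinomial or Euclidean. Suppose that $V$ is neither. We claim
that for some $j\ge2$ and some $s$,
\begin{equation}\label{eq:excess}
\EE_s\big(\Phi_1(1-\Phi_j)\big)\ge\frac1{6n_j}.
\end{equation}
Let $V_1$ be Euclidean, with integers $d_s\le6$. Then some $T_s^{d_s}$ is non-scalar on some
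$V_j$, and its powers alone give (\ref{eq:excess}). Let $V_1$ be trinomial. Then $k\ge2$, and
$V_2$ has at least three non-scalar local monodromies. At one of these points, $T_s$ acts on
$V_1$ projectively as the identity or a reflection. So $\Phi_1\ge1/2$ on all its powers, and
(\ref{eq:excess}) holds for $j=2$.

By (\ref{eq:beta}) and (\ref{eq:excess}),
\[
b(V_1\otimes V_j)\ge n_j^2\,b(V_1)+\tfrac16\,n_1^2n_j\ge n_1n_j\big(\tfrac16n_1-2\big).
\]
This contradicts the almost rigidity of $V_1\otimes V_j$. \qed

\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{main}}

The statement about primitive systems is Lemma \ref{prim}. Let $V$ be any almost rigid sequence
of irreducible systems on $\PP^1$. Write $V=f_*W$ with $W$ primitive, and use the notation of
\S\ref{images}. If $w$ is constant, Lemma \ref{bounded} applies. So let $w\to\infty$. By Lemma
\ref{variance}, $W$ is almost rigid. By Lemma \ref{prim}, $X=\PP^1$ and $W$ is trinomial or
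Euclidean. Lemma \ref{variance} also gives, uniformly in $x$,
\begin{equation}\label{eq:close}
\Big\|v_x-\frac1m\,u^V_{f(x)}\Big\|=o\big(\sqrt{w/e_x}\big).
\end{equation}

Call $x$ {\em flat} if $\|u_x-(w/d_x)1_{K_x}\|^2\le2$ for a coset $K_x$ of $\mu_{d_x}$ with
$d_x\le6$. If $W$ is Euclidean, take for $K_x$ the coset of $\mu_{d_x}$ containing the
eigenvalues of $T_x$. These squared norms then add up to $-b(W)\le2$, so all points are flat. If
$W$ is trinomial, all points are flat with $d_x=1$, except for the two points $x_0,x_\infty$ at
which the eigenvalues are simple.

For flat $x$, put $\widetilde K_x=\{\lambda:\lambda^{e_x}\in K_x\}$. This is a coset of
$\mu_{e_xd_x}$. Let $p_x$ be the uniform probability distribution on it. Then
$\|v_x-wp_x\|^2\le2/e_x$. For flat points $x,y$ of one fiber, (\ref{eq:close}) gives
$\|p_x-p_y\|^2=o(1/e_x+1/e_y)$. On the other hand, two different cosets of sizes $A$ and $B$
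share at most $(A+B)/3$ points. So $\widetilde K_x\ne\widetilde K_y$ would imply
$\|p_x-p_y\|^2\ge(1/e_x+1/e_y)/18$. We conclude that
\begin{equation}\label{eq:coset}
\widetilde K_x=\widetilde K_y\qquad\mbox{for flat points $x,y$ in the same fiber}.
\end{equation}

Let $W$ be Euclidean. By (\ref{eq:coset}), the number $d_s=e_xd_x$ depends only on $s=f(x)$, and
$T_s^{d_s}$ is scalar. The Hurwitz formula gives
\[
m\Big(\sum_s(1-1/d_s)-2\Big)=\sum_x(1-1/d_x)-2=0.
\]
So $V$ is Euclidean.

Let $W$ be trinomial. Since $\|v_x\|^2\ge w/e_x$, formula (\ref{eq:close}) shows that
$\|v_x\|/\|v_y\|\to1$, uniformly for $x,y$ in one fiber. For $x\in\{x_0,x_\infty\}$ we have
$\|v_x\|^2=w/e_x$, while $\|v_y\|^2\sim w^2/e_y$ for flat $y$. Hence the flat points in the fibers
of $x_0$ and $x_\infty$ have $e_y\ge w/2$. Every other fiber has a constant index $e_s$, by
(\ref{eq:coset}). Let $\sigma$ be the sum of $1-1/e_s$ over those other fibers.

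Suppose that $x_0$ and $x_\infty$ lie in one fiber, with $N$ points. The Hurwitz formula reads
$m\sigma=m+N-2$, and $0\le N-2\le2m/w$. So $1\le\sigma<7/6$. This forces $\sigma=1$, with exactly
two indices $e_s=2$. The monodromy group of $f$ is then generated by two involutions without
fixed points. By transitivity, their product has two cycles of length $m/2$. The eigenvalues at
$x_\infty$ lie in a coset of $\mu_{k+l}$, and those at $x_0$ lie in the union of a coset of
$\mu_k$ and a coset of $\mu_l$. Since $k,l$ are coprime, at most two eigenvalues are shared. Hence
\[
\delta(x_0,x_\infty)=\tfrac m2\,\|u_{x_0}-u_{x_\infty}\|^2\ge m(w-2).
\]
By Lemma \ref{variance}, this contradicts almost rigidity.

So we may assume that $f(x_0)=0$ and $f(x_\infty)=\infty$. Now
$m\sigma=N_0+N_\infty-2\le4m/w$. Therefore $\sigma=0$, and $f$ is unbranched over $\CC^*$. By
(\ref{eq:coset}), the one-point sets $K_x$ are constant on each fiber over $\CC^*$. After a twist
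of $V$ they are all equal to $\{1\}$. Then $\rho(V)=1$ by (\ref{eq:rho}), so $V$ is
hypergeometric. \qed

\subsection{Proof of Corollary \ref{cor}}

For bounded $n$, formula (\ref{eq:b}) bounds the number of non-scalar local monodromies. The
systems in the list have at most four of them. This proves (i). Part (ii) follows from (i),
Theorem \ref{main} and Jordan's theorem.

In (iii), Jordan's theorem disposes of bounded ranks, and Euclidean systems have solvable
monodromy. Pull-backs and direct images by cyclic coverings do not change the set of non-abelian
composition factors. So by \S\ref{list:h} it remains to consider the systems of rank at most 8,
the trinomial systems, and the direct images of systems of rank 1 by $\varphi_{k,l}$ with $k,l$
coprime. In the last two cases the monodromy group has an abelian normal subgroup with quotient
$S_{k+l}$.

For (iv), write $V=f_*W$ with $W$ primitive. Since $f^*V$ contains $W$, it is enough to treat
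$W$. By Lemma \ref{variance}, $b(W)$ is bounded. If $w$ is large, then $W$ is trinomial or
Euclidean by Lemma \ref{prim}. We then use the covering $\varphi_{k,l}$ of degree $w+1$, or the
covering of \S\ref{list:e}. If $w$ is bounded, then so are $g(X)$, the number of non-scalar local
monodromies, and the order of the projective monodromy group of $W$. The Galois covering with that
group has bounded degree and genus, and it splits $W$ into systems of rank 1. \qed

\section{Appendix}

This section collects the standard facts and the published estimates used above.

\subsection{Systems and their cohomology}\label{app:systems}

By the Riemann--Hilbert correspondence, our systems are the linear differential systems with only
algebraic solutions, up to rational gauge transformations. We put $T_x=1$ at the non-singular
points. Let $j$ be the inclusion of the non-singular locus of a system $V$ of rank $n$, and put
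$h^i(V)=\dim H^i(X,j_*V)$. The Euler--Poincar\'e formula is
\begin{equation}\label{eq:euler}
h^1(V)-2h^0(V)=(2g(X)-2)\,n+\sum_x\rank(T_x-1).
\end{equation}
Thus $b(V)=h^1(\End V)-2h^0(\End V)$. For irreducible $V$, the number of accessory parameters is
$a(V)=h^1(\End V)$; see \cite[Chapter 1]{Katz}. For a Galois covering, the cohomology of $V$ is
the invariant part of the cohomology of the pull-back.

Direct images correspond to induced representations. Hence every irreducible system is a direct
image of a primitive one. The fundamental group of a punctured curve is free. So a projective
representation with finite image lifts to $\mathrm{SL}_n(\CC)$ with finite image, and it defines a
system up to twist. For Clifford theory and Jordan's theorem, see \cite{Isaacs}. Jordan's theorem
says that a finite subgroup of $\mathrm{GL}_n(\CC)$ has an abelian normal subgroup whose index is
bounded in terms of $n$. In a primitive group this subgroup is scalar.

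\subsection{Levelt's theorem}\label{app:levelt}

Suppose that $T_0T_tT_\infty=1$, that these matrices generate an irreducible group, and that
$\rank(T_t-1)=1$. Then $T_0^{-1}$ and $T_\infty$ are simultaneously conjugate to the companion
matrices of their characteristic polynomials \cite[\S3]{BH}. So a hypergeometric system is
determined by $t$ and the eigenvalues of $T_0$ and $T_\infty$. These eigenvalues are simple when
the monodromy is finite.

\subsection{Character estimates}\label{app:char}

Let $L$ be a finite quasisimple group of Lie type over $\FF_q$. Let $\chi\ne1$ be an irreducible
character, and let $g\in L$ be non-central. We need the following two results only when $|L|$ is
large.
\begin{itemize}
\item (Gluck \cite{Gluck1,Gluck2}.) The ratio $|\chi(g)|/\chi(1)$ is at most $19/20$, and it
tends to 0 uniformly as $q\to\infty$.
\item (Larsen, Shalev, Tiep \cite[Theorem 1.2.1]{LST}.) Suppose that $L$ is classical, and that
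every eigenspace of $g$ on the natural module over $\overline{\FF}_q$ has codimension at least
$\nu$. Then $|\chi(g)|/\chi(1)\le q^{-\sqrt\nu/481}$.
\end{itemize}
For symmetric and alternating groups of large degree $M$, we use the following.
\begin{itemize}
\item (Schur \cite{Schur}, Rasala \cite{Rasala}.) Fix $K$. An irreducible projective
representation of $A_M$ or $S_M$ of degree at most $M^K$ comes from a linear representation with
partition $(M-k,\mu)$, where $k$ is bounded in terms of $K$.
\item (\cite[\S I.7, Example 14]{Macdonald}.) For fixed $k$ and $\mu$, the character of that
representation is a polynomial in the numbers $X_i$ of cycles of length $i$, independent of $M$.
It has degree $k$ when $X_i$ is given the weight $i$. The coefficient of $X_1^k$ is positive.
\item (M\"uller, Schlage-Puchta \cite[Theorem B]{MSP}.) There is an absolute constant $\kappa>0$
such that
\begin{equation}\label{eq:msp}
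\frac{|\chi(g)|}{\chi(1)}\le\chi(1)^{-\kappa\log(M/F)/\log M}
\end{equation}
for all irreducible characters $\chi$ of $S_M$ and all $g\in S_M$. Here $F$ is the number of
fixed points of $g$, or 1 if there are none.
\end{itemize}

\small
\begin{thebibliography}{MSP07}

\bibitem[Bel22]{Belkale} P.~Belkale. Rigid local systems and the multiplicative eigenvalue
problem. {\em Ann. of Math.}, 195:911--995, 2022.

\bibitem[BH89]{BH} F.~Beukers and G.~Heckman. Monodromy for the hypergeometric function
${}_nF_{n-1}$. {\em Invent. Math.}, 95:325--354, 1989.

\bibitem[EOR07]{EOR} P.~Etingof, A.~Oblomkov, and E.~Rains. Generalized double affine Hecke
algebras of rank 1 and quantized del Pezzo surfaces. {\em Adv. Math.}, 212:749--796, 2007.

\bibitem[FM01]{FM} D.~Frohardt and K.~Magaard. Composition factors of monodromy groups.
{\em Ann. of Math.}, 154:327--345, 2001.

\bibitem[Glu93]{Gluck1} D.~Gluck. Character value estimates for non-semisimple elements.
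{\em J. Algebra}, 155:221--237, 1993.

\bibitem[Glu95]{Gluck2} D.~Gluck. Sharper character value estimates for groups of Lie type.
{\em J. Algebra}, 174:229--266, 1995.

\bibitem[GT90]{GT} R.~M. Guralnick and J.~G. Thompson. Finite groups of genus zero.
{\em J. Algebra}, 131:303--341, 1990.

\bibitem[Har94]{Haraoka} Y.~Haraoka. Finite monodromy of Pochhammer equation.
{\em Ann. Inst. Fourier}, 44:767--810, 1994.

\bibitem[Isa76]{Isaacs} I.~M. Isaacs. {\em Character Theory of Finite Groups}. Academic Press,
1976.

\bibitem[Kat96]{Katz} N.~M. Katz. {\em Rigid Local Systems}. Annals of Mathematics Studies 139,
Princeton University Press, 1996.

\bibitem[LST11]{LST} M.~Larsen, A.~Shalev, and P.~H. Tiep. The Waring problem for finite simple
groups. {\em Ann. of Math.}, 174:1885--1950, 2011.

\bibitem[Mac95]{Macdonald} I.~G. Macdonald. {\em Symmetric Functions and Hall Polynomials}.
Second edition, Oxford University Press, 1995.

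\bibitem[MSP07]{MSP} T.~W. M\"uller and J.-C. Schlage-Puchta. Character theory of symmetric
groups, subgroup growth of Fuchsian groups, and random walks. {\em Adv. Math.}, 213:919--982,
2007.

\bibitem[NZ24]{NZ} D.~Neftin and M.~E. Zieve. Monodromy groups of indecomposable coverings of
bounded genus. Preprint, 2024.

\bibitem[RRV18]{RRV} D.~Radchenko and F.~Rodriguez Villegas. Goursat rigid local systems of rank
four. Preprint, 2018.

\bibitem[Ras77]{Rasala} R.~Rasala. On the minimal degrees of characters of $S_n$.
{\em J. Algebra}, 45:132--181, 1977.

\bibitem[Sch11]{Schur} I.~Schur. \"Uber die Darstellung der symmetrischen und der alternierenden
Gruppe durch gebrochene lineare Substitutionen. {\em J. Reine Angew. Math.}, 139:155--250, 1911.

\bibitem[Sch73]{Schwarz} H.~A. Schwarz. Ueber diejenigen F\"alle, in welchen die Gaussische
hypergeometrische Reihe eine algebraische Function ihres vierten Elementes darstellt.
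{\em J. Reine Angew. Math.}, 75:292--335, 1873.

\bibitem[Sim91]{Simpson} C.~T. Simpson. Products of matrices. In {\em Differential Geometry,
Global Analysis, and Topology}, CMS Conf. Proc. 12, pages 157--185. Amer. Math. Soc., 1991.

\bibitem[Vid13]{Vidunas} R.~Vid\=unas. Darboux evaluations of algebraic Gauss hypergeometric
functions. {\em Kyushu J. Math.}, 67:249--280, 2013.

\end{thebibliography}

\end{document}
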